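\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}

\title{Worst-case and typical F\"uredi--Hajnal limits of permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A binary matrix \emph{avoids} a $k\times k$ permutation matrix $P$ if none of its $k\times k$ submatrices has $1$-entries at all the positions where $P$ has them. By the Marcus--Tardos theorem, the maximum number of $1$-entries in an $n\times n$ matrix avoiding $P$ is $(c_P+o(1))n$ for a constant $c_P$, the \emph{F\"uredi--Hajnal limit} of $P$.

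We prove that $c_P\le 2^{k^{1/2+o(1)}}$ for every $k\times k$ permutation matrix $P$. The exponent $1/2$ is optimal, and the best previous bound valid for all $P$ was $2^{(4+o(1))k}$.

We also prove that $c_P=2^{\Theta(\sqrt k)}$ asymptotically almost surely for a random $P$, which answers a question of Geneson. Both results hold for Stanley--Wilf limits as well.
\end{abstract}

\section{Introduction}

A binary matrix $A$ \emph{contains} a binary matrix $B$ if some submatrix of $A$ of the same size as $B$ has a $1$-entry wherever $B$ has one. Otherwise $A$ \emph{avoids} $B$. We write $[n]=\{1,\dots,n\}$. The \emph{$k$-permutation matrix} $P$ of a permutation $\pi$ of $[k]$ has its $1$-entries at the positions $(i,\pi(i))$.

Let $\ex_P(n)$ be the largest number of $1$-entries in a $P$-avoiding $n\times n$ binary matrix. Marcus and Tardos~\cite{MT} proved that $\ex_P(n)=O(n)$, as conjectured by F\"uredi and Hajnal~\cite{FH}. The function $\ex_P$ is superadditive~\cite{PT}, so the \emph{F\"uredi--Hajnal limit} satisfies
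\[
c_P=\lim_{n\to\infty}\ex_P(n)/n=\sup_n \ex_P(n)/n .
\]
The \emph{Stanley--Wilf limit} $s_P$ is the limit of the $n$th root of the number of $P$-avoiding $n$-permutation matrices. Cibulka~\cite{Cib} showed that $s_P\le 2.88c_P^2$ and $c_P=O(s_P^{4.5})$.

The argument of Marcus and Tardos gives $c_P\le 2^{O(k\log k)}$. Fox~\cite{Fox} lowered this to $2^{O(k)}$, and Cibulka and Kyn\v{c}l~\cite{CK} to $2^{(4+o(1))k}$. These proofs find a complete $k\times k$ interval minor, and no proof of this kind can give $2^{o(k)}$. Fox also discovered that $c_P$ can be superpolynomial in $k$. In the form reported in~\cite{CK}, his lower bounds are $2^{\Omega(\sqrt k)}$ for some $k$-permutation matrices and $2^{\Omega(\sqrt{k/\log k})}$ for almost all of them. (The arXiv version of~\cite{Fox} has the exponent $1/4$ in place of $1/2$.)

Subexponential upper bounds have been known only under assumptions on $P$. Cibulka and Kyn\v{c}l~\cite{CK} obtained them for several structured families and for matrices in which no distance vector is repeated often. In particular, they proved that a random $P$ asymptotically almost surely (a.a.s.) satisfies $\log c_P=O(k^{2/3}\log^{7/3}k/(\log\log k)^{1/3})$. Geneson~\cite{Gen} recently improved this to $O(\sqrt k\log^{5/2}k)$, using the fact that the $1$-entries of a random $P$ are evenly spread. He asked whether the true order is $\sqrt k$.

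\subsection{New results}

Our first theorem needs no assumption on $P$.

\begin{theorem}\label{thm:all}
For every $k\ge3$ and every $k$-permutation matrix $P$,
\[
c_P\le 2^{\sqrt k\,(\log k)^{O(\log\log k)}} .
\]
\end{theorem}

Our second theorem answers Geneson's question.

\begin{theorem}\label{thm:random}
There are constants $a,b>0$ such that a uniformly random $k$-permutation matrix $P$ a.a.s.\ satisfies
\[
2^{a\sqrt k}\le c_P\le 2^{b\sqrt k}.
\]
\end{theorem}

Cibulka's inequalities transfer both results to $s_P$.

\begin{corollary}
The maxima of $\log c_P$ and of $\log s_P$ over all $k$-permutation matrices are both $k^{1/2+o(1)}$. For a random $P$, a.a.s.\ $\log s_P=\Theta(\sqrt k)$.
\end{corollary}

We use three known results. The first turns a density bound for one matrix size into a bound on $c_P$.

\begin{theorem}[{\cite[Theorem 1.5]{CK}}]\label{thm:CK}
If $u\in\mathbb N$, $1/u<q<1$ and $\ex_P(u)<qu^2$, then $c_P\le 2u^{3+\lceil-\log u/\log q\rceil}$.
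\end{theorem}

Let $f_P(t,s)$ be the largest number of rows of a $P$-avoiding matrix with $t$ columns and at least $s$ $1$-entries in each row. The second result is Fox's recursion~\cite[Lemma 12]{Fox}: for $s\le t$,
\begin{equation}\label{eq:fox}
\ex_P(tn)\le (s-1)^2\,\ex_P(n)+t^2n\,\bigl(f_P(t,s)+f_{P^T}(t,s)\bigr).
\end{equation}
The third is a standard form of the local lemma; see, e.g.,~\cite{Gen}.

\begin{lemma}\label{lem:lll}
Consider finitely many events, each determined by a subset of a family of independent random variables. Suppose that for every event, the probabilities of all events sharing a variable with it, itself included, sum to at most $1/4$. Then with positive probability none of the events occurs.
\end{lemma}

Theorem~\ref{thm:all} is proved in Sections~\ref{sec:chains} and~\ref{sec:all}. The lower bound in Theorem~\ref{thm:random} is proved in Section~\ref{sec:lower}, and the upper bound in Sections~\ref{sec:host} and~\ref{sec:upper}. We write $\log$ for the binary logarithm and $\ln$ for the natural one, and we assume throughout that $k$ is large.

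\section{Chains of rectangles in random arrays}\label{sec:chains}

In this section we introduce a quantity that controls the greedy search for $P$, and we show that independent randomness cannot increase it by much.

An \emph{array} is a nonnegative function $M$ on $\Omega=[k]\times[2k]$. A \emph{rectangle} $R\subseteq\Omega$ is a product of two intervals, and $M(R)$ is the sum of $M$ over $R$. A \emph{chain} is a sequence of nonempty rectangles, each strictly below and strictly to the right of the preceding one. Let
\[
\Phi(M)=\max\Bigl\{\sum_b\sqrt{M(R_b)}:\ R_1,R_2,\dots\text{ is a chain}\Bigr\}.
\]
The function $\Phi$ is monotone and subadditive, and $\Phi(cM)=\sqrt c\,\Phi(M)$. An array has \emph{rank one} if $M(i,x)=a(i)f(x)$ with $a,f\ge0$. For such an array and a chain contained in a rectangle $H$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\sum_b\sqrt{M(R_b)}\le\sqrt{M(H)}.
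\end{equation}

\begin{lemma}\label{lem:decouple}
There is $L=L(k)=O(\log^2k)$, $L\ge1$, with the following property. If $M=\sum_vM_v$ is a finite sum of independent random arrays of rank one, each with finitely many values, then $\E\,\Phi(M)\le L\,\Phi(\E M)$.
\end{lemma}

\begin{proof}
Let $N=\E M$; we may assume $N\neq0$. Let $\Theta$ be the maximum of $\sum_v\min\{1,M_v(R)/N(R)\}$ over all rectangles with $N(R)>0$. For a fixed $R$, the summands are independent, lie in $[0,1]$ and have total expectation at most $1$. So the exponential of their sum has expectation at most $e^{e-1}$. There are at most $4k^4$ rectangles, and thus $\E\Theta\le\ln\E e^\Theta\le\theta:=4\ln k+4$.

Call $v$ \emph{heavy} in $R$ if $M_v(R)>N(R)$. At most $\Theta$ indices are heavy in $R$, and the others contribute at most $\Theta N(R)$ to $M(R)$. Hence every chain satisfies
\begin{equation}\label{eq:split}
\sum_b\sqrt{M(R_b)}\le\sqrt\Theta\,\Phi(N)+\sum_b\ \sum_{v\text{ heavy in }R_b}\sqrt{M_v(R_b)}.
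\end{equation}

We bound the double sum by a stopping-time argument. Let $h=\lceil\log k\rceil$. For $1\le l\le h$, divide the chain into consecutive groups of $2^{h-l}$ rectangles, the last group possibly shorter. The smallest rectangle containing a group is a \emph{hull of level $l$}. The only hull of level $0$ is $\Omega$. The hulls form a binary tree with leaves $R_b$, and the hulls of each level form a chain.

Charge the term $(v,b)$ to the first hull on the path from $\Omega$ to $R_b$ in which $v$ is heavy. If this is a hull $H$ with parent $H'$, then $v$ is not heavy in $H'$. By~\eqref{eq:cs}, the terms with this $v$ charged to $H$ sum to at most $\sqrt{M_v(H)}\le\sqrt{N(H')}$. So each level $l\ge1$ receives at most $2\Theta\Phi(N)$. The root receives at most
\[
\sum_{v\text{ heavy in }\Omega}\sqrt{M_v(\Omega)}\le M(\Omega)/\sqrt{N(\Omega)},
\]
whose expectation is $\sqrt{N(\Omega)}\le\Phi(N)$. These bounds do not depend on the chain, so we can take $L=\sqrt\theta+2h\theta+1$.
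\end{proof}

\section{Arbitrary permutation matrices}\label{sec:all}

In this section we prove Theorem~\ref{thm:all}. We choose the columns of an occurrence of $P$ at random and then find the rows greedily. The difficulty is that the $0$-entries of a column may be correlated with its rank among the chosen columns. We construct a distribution for which this has little effect.

\subsection{Samplers}

\begin{definition}
An \emph{$(s,D)$-sampler} is a probability distribution on increasing sequences $y_1<\dots<y_s$ in $[2^D]$. It is \emph{$(A,\eta)$-good} if the following holds for every finite family of functions $F_g\colon[2^D]\to[\eta,1]^{2k}$ and every assignment of a pair $(g(i),j(i))$, with $j(i)\in[s]$, to each $i\in[k]$. Draw an independent sample $y^g$ for each $g$. Let $M$ be the array whose $i$th row is $F_{g(i)}\bigl(y^{g(i)}_{j(i)}\bigr)$, and let $\overline M$ be the array whose $i$th row is the average of $F_{g(i)}$. Then $\E\,\Phi(M)\le A\,\Phi(\overline M)$.
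\end{definition}

For a set $I\subseteq[2^D]$, we write $F_g(I)$ for the average of $F_g$ over $I$.

\begin{lemma}\label{lem:square}
If there is an $(A,\eta)$-good $(s,D)$-sampler, then there is an $(A^2,\eta)$-good $(s^2,2D)$-sampler.
\end{lemma}

\begin{proof}
Divide $[2^{2D}]$ into $2^D$ equal intervals and select $s$ of them with the given sampler. Then apply the sampler independently in each selected interval. Conditionally on the first stage, apply the definition to the restrictions of the functions $F_g$ to the selected intervals. Then apply it to the functions $I\mapsto F_g(I)$.
\end{proof}

The next lemma undoes the squaring of $A$, at the cost of increasing $D$. From now on, let
\[
A=4L^2\qquad\text{and}\qquad Q=\lceil A^4(1+2\ln k)\rceil .
\]

\begin{lemma}\label{lem:boost}
Let $k^{-2}\le\eta\le1$. If there is an $(A^2,\eta/Q)$-good $(s,D)$-sampler, then there is an $(A,\eta)$-good $(s,QD)$-sampler.
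\end{lemma}

\begin{proof}
Choose $\tau\in\{0,\dots,Q-1\}$ uniformly. Divide $[2^{QD}]$ into $2^{\tau D}$ equal intervals and choose one of them, $I$, uniformly. Divide $I$ into $2^D$ equal subintervals and select $s$ of them with the given sampler. Finally, choose an independent uniform element in each selected subinterval.

Let $I_g$ be the interval $I$ in the sample $y^g$. For a subinterval $Z$ of $I_g$, define coordinatewise
\[
G_g(Z)=\max\bigl\{\eta/Q,\ F_g(Z)\cdot\mathbf 1[F_g(Z)>8F_g(I_g)]\bigr\}\in[\eta/Q,1]^{2k}.
\]
For $i\in[k]$, let $g=g(i)$ and let $Z$ be the $j(i)$th selected subinterval of $I_g$. Define four arrays $M_1,\dots,M_4$ whose $i$th rows are, respectively, $F_g(Z)$, $F_g(I_g)$, $G_g(Z)$ and the average of $G_g$. Then $M_1\le8M_2+M_3$.

Given all the selected subintervals, $M$ is a sum of independent arrays of rank one, indexed by the pairs $(g,j)$, and its expectation is $M_1$. Both $M_2$ and $M_4$ are sums of independent arrays of rank one, indexed by $g$. Given the intervals $I_g$, the assumption on the sampler yields $\E\Phi(M_3)\le A^2\Phi(M_4)$. By Lemma~\ref{lem:decouple},
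\begin{equation}\label{eq:boost}
\E\Phi(M)\le L\,\E\Phi(M_1)\le L^2\bigl(\sqrt8\,\Phi(\E M_2)+A^2\,\Phi(\E M_4)\bigr).
\end{equation}
Clearly $\E M_2=\overline M$.

We bound $\E M_4$ by an entropy increment argument. Fix one coordinate of one function $F_g$. For $0\le\tau\le Q$, let $f_\tau$ be its average over the interval of the division into $2^{\tau D}$ parts that contains a fixed uniformly random element. Then $f_0,\dots,f_Q$ is a martingale with values in $[\eta,1]$, and
\begin{align*}
\E[f_{\tau+1}\ln f_{\tau+1}-f_\tau\ln f_\tau]
&=\E\bigl[f_{\tau+1}\ln(f_{\tau+1}/f_\tau)-f_{\tau+1}+f_\tau\bigr]\\
&\ge\E\bigl[f_{\tau+1}\mathbf 1[f_{\tau+1}>8f_\tau]\bigr].
\end{align*}
The inequality holds since the middle integrand is nonnegative and $\ln8>2$. The left sides sum to at most $f_0\ln(1/\eta)$. Therefore
\[
\E M_4\le\frac{1+\ln(1/\eta)}Q\,\overline M\le A^{-4}\,\overline M .
\]
So~\eqref{eq:boost} is at most $(\sqrt8+1)L^2\Phi(\overline M)\le A\Phi(\overline M)$.
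\end{proof}

\begin{corollary}\label{cor:sampler}
There is an $(A,1/k)$-good $(k,D)$-sampler with $D=(\log k)^{O(\log\log k)}$.
\end{corollary}

\begin{proof}
Let $m=\lceil\log\log k\rceil$ and $\eta_i=Q^{i-m}/k$. Since $Q=(\log k)^{O(1)}$, we have $\eta_0\ge k^{-2}$. The only $(2,1)$-sampler satisfies $M\le2\overline M$, so it is $(A,\eta_0)$-good. By Lemmas~\ref{lem:square} and~\ref{lem:boost} and induction, for each $i\le m$ there is an $(A,\eta_i)$-good $(2^{2^i},(2Q)^i)$-sampler. Take $i=m$ and keep the first $k$ terms of the sample.
\end{proof}

\subsection{Dense matrices}

Let $D$ be as in Corollary~\ref{cor:sampler} and let $w=\lfloor\sqrt k/(2A)\rfloor$. As in~\cite{CK}, we search for $P$ greedily.

\begin{theorem}\label{thm:dense}
A binary matrix with $2k$ rows, $2^D$ columns and at most $w$ $0$-entries in each column contains every $k$-permutation matrix.
\end{theorem}

\begin{proof}
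Fix a permutation $\pi$. Let $F(y)$ be the vector that equals $1$ at the $0$-entries of column $y$ and $1/k$ elsewhere. Apply the sampler to this single function, with $j(i)=\pi(i)$. The array $\overline M$ has rank one and total sum at most $k(w+2)$. By~\eqref{eq:cs}, there are columns $y_1<\dots<y_k$ such that the array $M$ with rows $F(y_{\pi(i)})$ satisfies $\Phi(M)\le A\sqrt{k(w+2)}$.

Let $x_0=0$, and let $x_i$ be the first row after $x_{i-1}$ with a $1$-entry in column $y_{\pi(i)}$. If $x_k$ exists, we have found an occurrence. Otherwise at least $k$ rows were skipped. Let $X_i$ be the interval of rows skipped in step $i$. Then $|X_i|=M(\{i\}\times X_i)\le w$, and the nonempty rectangles $\{i\}\times X_i$ form a chain. Thus
\[
k\le\sum_i|X_i|\le\sqrt w\,\Phi(M)\le A\sqrt k\,(w+2)<k,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $u=2^{D+1}\ge2k$ and $\varepsilon=w/(4k)$. Consider a $u\times u$ matrix with at most $\varepsilon u^2$ $0$-entries. Its $2k$ rows with the fewest $0$-entries contain at most $wu/2$ of them, so at least $u/2$ columns have at most $w$ $0$-entries in these rows. By Theorem~\ref{thm:dense}, the matrix contains $P$. Hence $\ex_P(u)<(1-\varepsilon)u^2$, and Theorem~\ref{thm:CK} gives
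\[
\log c_P=O(D^2/\varepsilon)=O(D^2A\sqrt k)=\sqrt k\,(\log k)^{O(\log\log k)}.\qedhere
\]
\end{proof}

\section{A lower bound for almost all permutation matrices}\label{sec:lower}

In this section we prove the lower bound in Theorem~\ref{thm:random}. The construction, and the passage to dyadic intervals, are due to Fox~\cite{Fox}. We gain a factor $\sqrt{\log k}$ over the bound reported in~\cite{CK} by asking for large degrees instead of a complete interval minor.

\begin{proposition}\label{prop:lower}
Divide the rows and the columns of $P$ into $K$ intervals each. Suppose that every row interval and every column interval contains at least $d$ nonzero blocks, where $d$ is large. Then $c_P\ge2^{\lfloor d/400\rfloor/2}$.
\end{proposition}

\begin{proof}
Let $r=\lfloor d/400\rfloor$, $N=2^r$ and $q=8/d$. Start with the $N\times N$ matrix of $1$-entries. \emph{Erase} each product of two dyadic intervals independently with probability $q$, replacing its entries by zeros. The expected density of the result is $(1-q)^{(r+1)^2}\ge e^{-64r^2/d}\ge2^{-r/4}$.

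An occurrence of $P$ gives $K$ disjoint row intervals and $K$ disjoint column intervals. Let $u_1,\dots,u_K$ and $v_1,\dots,v_K$ be the smallest dyadic intervals containing them. Each of the original intervals contains the midpoint of its dyadic interval. So the $u_a$ are distinct and ordered by their midpoints, and the same holds for the $v_b$.

Let $T$ be the tree of all dyadic intervals containing some $u_a$, and define $T'$ similarly for the $v_b$. If the block $(a,b)$ of $P$ is nonzero, then no product $u\times v$ with $u\supseteq u_a$ and $v\supseteq v_b$ was erased. There are at least $d\max\{|T|,|T'|\}$ such products, so the probability of this is at most $e^{-4(|T|+|T'|)}$. For $|T|=m$, there are at most $4^m2^m$ choices of $T$ together with the nodes $u_a$. Hence the matrix contains $P$ with probability at most $\bigl(\sum_{m\ge d}(8e^{-4})^m\bigr)^2\le4^{-d}$.

Some outcome therefore avoids $P$ and has at least $(2^{-r/4}-4^{-d})N^2\ge N^{3/2}$ $1$-entries. So $c_P\ge\ex_P(N)/N\ge2^{r/2}$.
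\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:random}]
Let $K=\lfloor\sqrt k/2\rfloor$ and divide the rows and columns as evenly as possible. Each interval has at least $3K$ elements, and fewer than $K/2$ intervals cover at most $0.6k$ elements. So the probability that some interval has fewer than $K/2$ nonzero blocks is at most $2K\cdot2^K\cdot0.6^{3K}=o(1)$. Apply Proposition~\ref{prop:lower} with $d=\lceil K/2\rceil$.
\end{proof}

\section{Point sets with few empty cells}\label{sec:host}

Theorem~\ref{thm:CK} loses logarithmic factors, so it cannot be used for Theorem~\ref{thm:random}. In this section we prove a substitute.

A finite subset of $[0,R)^2$ \emph{contains} $P$ if it has points $(x_i,y_{\pi(i)})$, $i\in[k]$, with $x_1<\dots<x_k$ and $y_1<\dots<y_k$. A \emph{row strip of depth $j$} is a set $[a2^{-j},(a+1)2^{-j})\times[0,R)$ with $a$ an integer. \emph{Column strips} are defined symmetrically, and a \emph{strip} is either of these. A \emph{cell of depth $j$} is the intersection of a row strip and a column strip of depth $j$.

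\begin{proposition}\label{prop:host}
There is a constant $C$ with the following property. Let $R$ be a large power of $2$ and let $J=4\log R$. If $c_P>2^{200R}$, then there is a finite $P$-avoiding set $S\subset[0,R)^2$ such that, for $0\le j\le J$, every strip of depth $j$ has at most $C(j+1)^52^j$ cells of depth $j$ that contain no point of $S$.
\end{proposition}

\begin{proof}
Let $\rho=4R=2^\ell$ and $r=8\rho$. Take $t=2^r$ and $s=2^{r/2}$ in~\eqref{eq:fox}, divide by $n$ and let $n\to\infty$. We get $c_P\le2^{2r}(f_P(t,s)+f_{P^T}(t,s))$. The statement is symmetric under transposition. So we may assume that there is a $P$-avoiding matrix with $2^r$ rows, $2^{3r}$ columns and at least $2^{r/2}$ $1$-entries in each column. We view dyadic intervals as nodes of a binary tree.

\medskip\noindent\emph{Step 1: common row intervals.}
Fix a column. For a row node $u$, let $n(u)$ be the number of $1$-entries of the column in $u$, and let $\psi(u)=n(u)2^{\mathrm{depth}(u)/4}$. Let $u_1$ maximize $\psi$. Given $u_a$, let $X_a$ be its child with the smaller value of $n$, and let $u_{a+1}$ maximize $\psi$ in the subtree of the other child. Then $\psi(u_{a+1})\ge\psi(u_a)/2$. For $a\le\rho$ we thus have $\psi(u_a)\ge2^{3r/8}$ and $n(u_a)\ge2^\rho$. In particular, $X_1,\dots,X_\rho$ exist, are disjoint and have height at least $\rho-1$.

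By maximality, a node $i$ levels below $u_a$ has $n\le2^{-i/4}n(u_a)$. Hence $n(X_a)\ge(1-2^{-1/4})n(u_a)$, and a node $i$ levels below $X_a$ has $n\le8\cdot2^{-i/4}n(X_a)$.

The intervals $X_a$ are determined by one root-to-leaf path and a set of depths, which gives at most $4^r$ possibilities. We keep $2^r$ columns with the same $X_1,\dots,X_\rho$.

For a column $y$, let $\mu_y$ be the measure on rows that spreads mass $1$ evenly over the $1$-entries of $y$ in each $X_a$. For a node $v$ of the tree on the kept columns, let $\mu_v$ be the average of $\mu_y$ over $y\in v$. For $j\le J$, let $\mathcal N_j$ be the set of nodes $4j+20$ levels below some $X_a$. Then
\begin{equation}\label{eq:small}
\mu_v(u)\le2^{-j}/4\qquad\text{for all }v\text{ and all }u\in\mathcal N_j .
\end{equation}

\medskip\noindent\emph{Step 2: a range of scales in which the measures change slowly.}
Let $\Delta_j(v,v')=\sum_{u\in\mathcal N_j}\bigl(\sqrt{\mu_v(u)}-\sqrt{\mu_{v'}(u)}\bigr)^2$, and let $v^-$ denote the parent of $v$. The entropy $-\sum_{u\in\mathcal N_j}\mu_v(u)\ln\mu_v(u)$ lies in $[0,\rho(4j+20)]$. Its expected decrease from $v^-$ to a random child $v$ is the expected relative entropy of $\mu_v$ with respect to $\mu_{v^-}$ on $\mathcal N_j$. This relative entropy is at least the squared Hellinger distance $\Delta_j(v,v^-)$.

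Choose a uniformly random depth in $\{0,\dots,r/2-1\}$ and a uniformly random column node $v_0$ of that depth. Let $V_\tau$ be the set of nodes $\tau$ levels below $v_0$. The entropy decreases telescope, so for $1\le\tau\le r/2$,
\begin{equation}\label{eq:slow}
\E\ 2^{-\tau}\sum_{v\in V_\tau}\Delta_j(v,v^-)\le\frac{\rho(4j+20)}{r/2}=j+5.
\end{equation}

Let $\nu=\mu_{v_0}$ and $\tau_j=\max\{0,\ell-j-13\}$. Call $u\in\mathcal N_j$ \emph{faded} if $\mu_v(u)<\nu(u)/4$ for some $v\in V_{\tau_j}$. In that case
\[
\tfrac12\sqrt{\nu(u)}\le\sum_{\tau=1}^{\tau_j}\ \max_{v\in V_\tau}\Bigl|\sqrt{\mu_v(u)}-\sqrt{\mu_{v^-}(u)}\Bigr| .
\]
By~\eqref{eq:slow} and Minkowski's inequality, the faded nodes of $\mathcal N_j$ have expected $\nu$-measure at most
\[
4\Bigl(\sum_{\tau=1}^{\tau_j}\sqrt{2^\tau(j+5)}\Bigr)^2\le49(j+5)2^{-j-13}\rho .
\]
The sum of these bounds over all $j$ is less than $\rho/8$.

Represent the rows, in order, by subintervals of $[0,\rho)$ with lengths given by $\nu$. Represent the columns of $v_0$ by equal subintervals of $[0,\rho)$. Let $G\subseteq[0,\rho)$ be the set of points that lie in no faded node. For $x,y\in[0,\rho)$, take $u\in\mathcal N_j$ containing $x$ and $v\in V_{\ell+j+2}$ containing $y$. Put $e_j(x,y)=1$ if $\mu_v(u)=0$, and $e_j(x,y)=0$ otherwise.

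If $v'\in V_{\tau_j}$ is the ancestor of $v$, then $\int_Ge_j(x,y)\,dx\le4\Delta_j(v,v')$. The nodes $v$ and $v'$ are at most $2j+15$ levels apart. So~\eqref{eq:slow} and the Cauchy--Schwarz inequality give
\[
\E\int_0^\rho\!\!\int_Ge_j\,dx\,dy\le4(2j+15)^2(j+5)\rho .
\]
Let $W=\sum_{j\le J}(j+1)^{-5}e_j$. By Markov's inequality, we can fix $v_0$ so that $G$ has measure at least $\rho/2$ and $\int_0^\rho\int_GW\,dx\,dy=O(\rho)$.

\medskip\noindent\emph{Step 3: new coordinates.}
By Markov's inequality again, there are sets $G_1\subseteq G$ and $G_2\subseteq[0,\rho)$ of measure $R$, and a constant $C'$, such that
\[
\int_0^\rho W(x,y)\,dy\le C'\quad(x\in G_1),\qquad\int_GW(x,y)\,dx\le C'\quad(y\in G_2).
\]
Let $\alpha(x)$ be the measure of $G_1\cap[0,x)$, and let $\beta(y)$ be the measure of $G_2\cap[0,y)$. Both maps are nondecreasing and $1$-Lipschitz. For each $1$-entry in a column of $v_0$ and a row of some $X_a$, take the midpoints $x,y$ of its row and column, and put $(\alpha(x),\beta(y))$ into $S$ if it lies in $[0,R)^2$. Then $S$ avoids $P$.

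Consider an empty cell of depth $j$. Let $x\in G_1$ and $y\in G_2$ be mapped into the open middle halves of its two sides. The nodes $u,v$ defining $e_j(x,y)$ have length at most $2^{-j}/4$, by~\eqref{eq:small} and the choice of $V_{\ell+j+2}$. So $u\times v$ is mapped into the cell, and $e_j(x,y)=1$.

For a given row strip, fix one such $x$. Each empty cell of the strip contributes at least $(j+1)^{-5}2^{-j}/2$ to $\int W(x,y)\,dy$. So there are at most $2C'(j+1)^52^j$ empty cells in the strip. Column strips are handled in the same way.
\end{proof}

\section{An upper bound for almost all permutation matrices}\label{sec:upper}

In this section we finish the proof of Theorem~\ref{thm:random}.

\subsection{Outline of the proof and parameters}

We generate $P$ from a Poisson process and try to place its points on the set $S$ from Proposition~\ref{prop:host}. Some points will fall into empty cells. In Subsection~\ref{sub:sparse} we show that this is harmless if such points are well separated. In Subsection~\ref{sub:layout} we separate them by translating intervals of rows and columns on a sequence of scales, as in multiscale arguments from percolation theory. In Subsection~\ref{sub:shift} we choose the translation on the largest scale, in a way that works for all sets $S$.

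Let $T=10^6$ and $t=10^{10}$, and let $j_0$ be a sufficiently large integer constant. Put
\[
j_i=1000^ij_0,\qquad\lambda_i=2^{j_i},\qquad\delta=\lambda_0^{-t},\qquad K=\bigl\lceil\sqrt{2k/\delta}\bigr\rceil .
\]
Let $R$ be the power of $2$ in $[20K,40K)$ and let $J=4\log R$. Let $I$ be the largest index with $\lambda_I\le K^{1/100}$; then $\lambda_I\ge K^{10^{-5}}$. We call a finite set $S\subset[0,R)^2$ \emph{admissible} if it satisfies the bounds on empty cells from Proposition~\ref{prop:host}. It is enough to show that a.a.s.\ every admissible set contains $P$, since then $c_P\le2^{200R}=2^{O(\sqrt k)}$.

\subsection{Sparse placements}\label{sub:sparse}

Fix an admissible $S$. We take a second copy of $[0,R)^2$, the \emph{model square}. Its strips and cells of depth $j_i$ are said to have \emph{level} $i$.

Let $1\le i\le I$. A strip of level $i$ is given by an integer part and $j_i$ binary digits. Insert a \emph{slot} of $35$ arbitrary digits after each of the digits number $j_1,\dots,j_i$. The result is a strip of depth $d_i=j_i+35i$ in the original square, called a \emph{variant} of the given strip. A variant of a cell is the intersection of a variant of its row strip with a variant of its column strip.

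A cell of level $i$ is \emph{damaged} if one of its variants contains no point of $S$. Let $U_i$ be the union of the damaged cells of level $i$, and let $U_0=\emptyset$. Then $U_i\subseteq U_{i+1}$. A strip of level $i$ has at most $\kappa_i\lambda_i$ damaged cells of level $i$, where $\kappa_i=C(d_i+1)^52^{70i}$. As $j_0$ is large, $\kappa_{i+1}\le\lambda_i^{0.1}$ for all $i\ge0$. We obtain two facts.
\begin{itemize}
\item[(U1)] For $0\le i<I$, the set $U_{i+1}$ meets every strip of level $i$ in area at most $\lambda_i^{-0.9}$.
\item[(U2)] Every strip of depth $0$ has at most $\lambda_i^{2.1}$ damaged cells of level $i$.
\end{itemize}

For a cell $c$ of level $I$, let $z(c)$ be the maximum, over its variants, of the fraction of cells of depth $J$ in the variant that are empty. The \emph{weight} of $c$, and of each point in $c$, is $\min\{1,32t\,z(c)\}$. The sum of $z$ over a strip of level $I$ is at most $C(J+1)^52^{70I}\lambda_I$, and $I=O(\log\log K)$. This gives a third fact.
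\begin{itemize}
\item[(U3)] The cells in a strip of level $I$ have total weight at most $\lambda_I^{1.1}$.
\end{itemize}

Consider a set of at most $K^2$ points in the model square, no two sharing a coordinate. We call it \emph{sparse} if
\begin{itemize}
\item[(S1)] none of its points lies in $U_1$;
\item[(S2)] for $1\le i<I$, every strip of level $i$ has at most $t$ of its points in $U_{i+1}$;
\item[(S3)] in every strip of level $I$, its points have total weight at most $t$.
\end{itemize}

\begin{lemma}\label{lem:sparse}
If a sparse set contains $P$, then so does $S$.
\end{lemma}

\begin{proof}
A point \emph{stops at level $i<I$} if it lies in $U_{i+1}\setminus U_i$. It stops at level $I$ if it lies outside $U_I$ and has weight $1$. The remaining points are \emph{free}. No point stops at level $0$, and at most $t$ points stop at level $i$ in any strip of level $i$.

We assign a variant of its row strip to each point $p$, at its stopping level, or at level $I$ if $p$ is free. To fill slot $i$, let $c$ be the number of points that stop at level $i$, lie in the same row strip of level $i$ as $p$, and precede $p$. Write $2c+1$ into the slot if $p$ stops at level $i$, and $2c$ otherwise. These numbers are at most $2t<2^{35}$.

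Suppose that $p$ precedes $p'$, both have a slot $i$, and they share a row strip of level $i$. Then slot $i$ of $p$ is at most that of $p'$, and it is strictly smaller if one of them stops at level $i$. Hence the assigned row strips of any two points are disjoint and correctly ordered, except that two free points may get the same strip. We assign column strips in the same way.

A point that stops at level $i$ is not in $U_i$, so we can map it to a point of $S$ in its assigned cell.

The free points are handled by the argument of Geneson~\cite{Gen}. Each strip of depth $d_I$ consists of $2^{J-d_I}\ge2K^2$ strips of depth $J$. Place its free points, in order, on consecutive strips of depth $J$, starting at an independent uniformly random position in the first half. A free point of weight $\omega$ lands in an empty cell of depth $J$ with probability at most $4\omega/(32t)$. This event depends on two of the random positions. By (S3), the events depending on any one position have total probability at most $1/8$. By Lemma~\ref{lem:lll}, all free points can be placed in nonempty cells. We have mapped the sparse set into $S$ preserving both orders.
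\end{proof}

\subsection{Layouts}\label{sub:layout}

Define
\[
o_m=\lambda_m^{20},\qquad n_m=2^mo_m,\qquad L_m=\prod_{l<m}n_l,\qquad H_m=\prod_{l<m}(n_l+o_l).
\]
Then $n_m+o_m\le\lambda_m^{21}$, $L_m\le H_m\le5L_m$ and $H_m\le\lambda_m^{0.1}$. Let $N=\lceil K/L_I\rceil$, so that $2NH_I\le R$. Let $\Pi$ be a Poisson process of intensity $\delta$ on $[0,NL_I)^2$.

For $0\le m\le I$, divide each side of $[0,NL_I)^2$ into \emph{pieces of scale $m$}, of length $L_m$. Divide each side of $[0,2NH_I)^2$, in the model square, into \emph{segments of scale $m$}, of length $H_m$. An \emph{$m$-layout} is a pair of increasing maps from pieces of scale $m$ to segments of scale $m$, one for rows and one for columns. The \emph{content} of a product $A\times B$ of segments is the part of $\Pi$ in the product of the pieces mapped to $A$ and $B$, translated to $[0,L_m)^2$. It is empty if $A$ or $B$ is unused. A $0$-layout translates each unit square of $\Pi$ into the model square, preserving both orders.

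We \emph{refine} an $(m+1)$-layout to an $m$-layout by choosing an \emph{offset} in $\{0,\dots,o_m-1\}$ for each segment of scale $m+1$. The $n_m$ children of the piece mapped to this segment go to consecutive children of the segment, starting at the offset. A \emph{random refinement} uses independent uniform offsets.

A row segment $A$ and a column segment $B$ of scale $m$ are \emph{neighbors} if $A\times B$ meets $U_m$. By (U2), a segment of scale $m$ has at most $\lambda_m^3$ neighbors. The following definitions are stated for row segments and apply symmetrically to column segments.

\begin{definition}
Let $m<I$. In an $m$-layout, a \emph{threat} in a segment $A$ is a set of $t+1$ points of $\Pi$, or of one point if $m=0$, that some sequence of refinements to a $0$-layout places in $U_{m+1}$ and in a common row strip of level $m$ within $A$.

No segment of scale $0$ is \emph{bad}. In an $(m+1)$-layout, a segment is \emph{bad} if in a random refinement
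\begin{itemize}
\item[(a)] one of its children has probability more than $\lambda_m^{-30}$ of being bad, or
\item[(b)] the expected total number of threats in its children exceeds $\lambda_{m+1}^{-4}$.
\end{itemize}
\end{definition}

In this definition $\Pi$ is fixed. By induction, whether a segment $A$ of scale $m$ is bad depends only on the parts of $U_1,\dots,U_m$ in the rows of $A$ and on the contents of $A\times B$ for the neighbors $B$ of $A$.

\begin{lemma}\label{lem:refine}
An $(m+1)$-layout with no bad segment has a refinement with no bad segment and no threat.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_m$ and refine randomly. Consider the events that a given segment of scale $m$ is bad, and the events that a given set of points is a row threat or a column threat. Discard those of probability zero. An event of the first kind depends on at most $\lambda^3+1$ offsets, and one of the second kind on at most $t+2\le\lambda^3+1$.

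Fix the offset of a segment $B$ of scale $m+1$. The events of the first kind that depend on it concern children of $B$ or their neighbors. By (a), their total probability is at most $\lambda^{21}(\lambda^3+1)\lambda^{-30}$. The events of the second kind that depend on it concern threats in children of $B$ or in children of neighbors of $B$. By (b), their total probability is at most $(\lambda_{m+1}^3+1)\lambda_{m+1}^{-4}$. The sum of these two bounds is at most $3\lambda^{-6}$, so Lemma~\ref{lem:lll} applies.
\end{proof}

\begin{lemma}\label{lem:rare}
For every fixed $m$-layout and every segment of scale $m$, the probability over $\Pi$ that the segment is bad is at most $\lambda_m^{-T}$.
\end{lemma}

\begin{proof}
This is trivial for $m=0$. We pass from $m$ to $m+1$, writing $\lambda=\lambda_m$.

First we bound the probability of (b). Fix an $m$-layout and a row segment $A$. The points of a threat in $A$ come from one of at most $L_m$ unit rows of $\Pi$, and they go to one of $H_m\lambda$ strips of level $m$. Fix these two choices. Each unit square of the strip can then receive at most $L_m$ different unit squares of $\Pi$. So by (U1), the points lie in a fixed region of area at most $L_m\lambda^{-0.9}\le\lambda^{-0.8}$. The expected number of threats in $A$ is thus at most $\lambda^{1.2}\lambda^{-0.8(t+1)}\le\lambda^{-t/2}$ for $m\ge1$. For $m=0$ it is at most $\lambda^{1.2}\delta\le\lambda^{-t/2}$. By Markov's inequality, (b) has probability at most
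\[
\lambda^{21}\lambda^{-t/2}\lambda_{m+1}^4\le\lambda_{m+1}^{-T}/2 .
\]

Now we bound the probability of (a). Fix a child $A$ and let $\theta=\lambda^{-30}$. For a choice $\xi$ of the offsets, whether $A$ is bad depends on $\Pi$ only within a set $\mathcal S(\xi)$ of at most $\lambda^3$ products of two pieces of scale $m$. Placing a given product on a given $A\times B$ determines two offsets. So a given product belongs to $\mathcal S(\xi)$ with probability at most $\lambda^3/o_m^2=\lambda^{-37}$.

Let $q=3000$, and let $\xi_1,\dots,\xi_q$ be independent random choices of the offsets. Let $\mathcal E$ be the event that $A$ is bad for all of them and the sets $\mathcal S(\xi_l)$ are pairwise disjoint. The restrictions of $\Pi$ to disjoint regions are independent, so $\Pr(\mathcal E)\le\lambda^{-Tq}$ by induction.

On the other hand, fix $\Pi$ for which $A$ is bad with probability more than $\theta$. Choosing the $\xi_l$ one at a time shows that $\mathcal E$ has conditional probability at least $(\theta-q\lambda^{-34})^q\ge(\theta/2)^q$. Summing over the children, (a) has probability at most
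\[
\lambda^{21}(2\lambda^{30-T})^q\le\lambda_{m+1}^{-T}/2.\qedhere
\]
\end{proof}

\subsection{The largest scale}\label{sub:shift}

So far $S$ was fixed before $\Pi$. We now obtain a statement for all $S$ at once. Let $\lambda=\lambda_I$. A \emph{shift} $(a,b)\in\{0,\dots,N-1\}^2$ is the $I$-layout that maps the $i$th row piece to the $(i+a)$th row segment and the $i$th column piece to the $(i+b)$th column segment.

\begin{lemma}\label{lem:shift}
A.a.s.\ $\Pi$ has the following property. For every admissible $S$, there is a shift with no bad segment such that all its refinements to a $0$-layout satisfy {\rm(S3)}.
\end{lemma}

\begin{proof}
We consider two families of \emph{tests}, together with their transposes. In both, $A$ is a row segment of scale $I$.
\begin{enumerate}
\item For an admissible $S$, the test is that $A$ is bad.
\item Let $X'$ be a row strip of depth $j_I$ in $[0,L_I)^2$. Let $Z$ be a set of at most $\lambda^{1.3}$ pairs $(B,c)$, where $B$ is a column segment of scale $I$ and $c$ is a cell of depth $j_I$ in $X'$. The test is that, summed over $(B,c)\in Z$, the content of $A\times B$ has at least $t$ points in $c$.
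\end{enumerate}
Each test is determined by the contents of at most $\lambda^3$ products $A\times B$. For each shift, it holds with probability at most $K^{-3}$. For the first family this follows from Lemma~\ref{lem:rare}, and for the second from the bound $(\lambda^{1.3}\lambda^{-2})^t$. A test of the first family is specified by $A$ and at most $I\lambda^3$ damaged cells, by (U2). So there are at most $e^{\lambda^5}$ tests altogether.

Fix a test. The region of $\Pi$ that it reads under one shift overlaps the regions read under at most $\lambda^6$ shifts. If the test holds for $\lambda^{12}$ shifts, then it holds for $\lambda^6$ shifts with disjoint regions. This has probability at most $(N^2K^{-3})^{\lambda^6}\le e^{-\lambda^6}$. Hence a.a.s.\ every test holds for fewer than $\lambda^{12}$ shifts. Also, a.a.s.\ no unit square has more than $\log K$ points of $\Pi$. Fix such a $\Pi$ and any admissible $S$. At most $4N\lambda^{12}$ shifts have a bad segment.

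It remains to deal with (S3). Fix a row strip $X$ of level $I$ within a segment $A$, and a strip $X'$ as above. Let $\omega(B,c)$ be the largest weight of a cell of $X$ in $A\times B$ whose column position agrees with that of $c$ modulo $1$. By (U3), the sum of all values of $\omega$ is at most $L_I\lambda^{1.1}\le\lambda^{1.2}$.

For a shift $\sigma$, let $\Lambda_\sigma(\omega)$ be the sum over all $(B,c)$ of $\omega(B,c)$ times the number of points of the content of $A\times B$ in $c$. In any refinement of $\sigma$, the points placed in $X$ come from a single strip $X'$, and their total weight is at most the corresponding $\Lambda_\sigma(\omega)$.

The function
\[
\omega\mapsto\sum_\sigma\max\{0,\Lambda_\sigma(\omega)-t+1\}
\]
is convex. Our $\omega$ takes values in $[0,1]$, so it is a convex combination of indicator functions of sets $Z$ with $|Z|\le\lceil\lambda^{1.2}\rceil$. At such an indicator, only shifts for which the corresponding test holds contribute, and the function is at most $\lambda^{12}|Z|\log K\le\lambda^{14}$. So $\Lambda_\sigma(\omega)>t$ for at most $\lambda^{14}$ shifts.

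There are at most $2RL_I\lambda^2$ pairs $(X,X')$, counting column strips too. In total we have excluded at most $4N\lambda^{12}+2RL_I\lambda^{16}\le K^{1.2}<N^2$ shifts.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:random}]
A.a.s.\ $\Pi$ has between $k$ and $K^2$ points, no two sharing a coordinate. A uniformly random set of $k$ of them forms a uniformly random $k$-permutation matrix $P$. Assume that $\Pi$ also satisfies Lemma~\ref{lem:shift}, and let $S$ be admissible.

Start with the shift given by that lemma and apply Lemma~\ref{lem:refine} for $m=I-1,\dots,0$. The resulting $0$-layout satisfies (S3) by the choice of the shift. It satisfies (S1) and (S2) because there was no threat on any scale. So it places $\Pi$ as a sparse set, and $S$ contains $P$ by Lemma~\ref{lem:sparse}. Proposition~\ref{prop:host} now gives $c_P\le2^{200R}=2^{O(\sqrt k)}$.
\end{proof}

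\section{Concluding remarks}

Theorem~\ref{thm:random} determines the typical value of $\log c_P$ up to a constant factor. For the worst case, we have not been able to remove the factor $(\log k)^{O(\log\log k)}$ from Theorem~\ref{thm:all}. It arises from the $\log\log k$ applications of Lemma~\ref{lem:boost}. The method of Section~\ref{sec:upper} avoids such losses, but it relies on the independence of different parts of $P$.

\begin{question}
Is $c_P\le2^{O(\sqrt k)}$ for every $k$-permutation matrix $P$?
\end{question}

The constants in Theorem~\ref{thm:random} are very far apart.

\begin{question}
Does $(\log c_P)/\sqrt k$ converge in probability to a constant for a random $k$-permutation matrix $P$?
\end{question}

\end{document}
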